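\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\usepackage[margin=2.5cm]{geometry}

\title{Polynomial lower bounds for the Lyapunov exponents\\ of an Anderson model on a strip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\bf E}}
\newcommand{\Dd}{{\cal D}}
\newcommand{\Ee}{{\cal E}}
\newcommand{\Ff}{{\cal F}}
\newcommand{\Nn}{{\cal N}}
\newcommand{\Oo}{{\cal O}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\maketitle

\begin{abstract}
The localization length of the Anderson model on a strip of width $L$ is shown to be at most polynomial in $L$ and in the inverse coupling constant, at every energy. This holds for every bounded single-site density of finite variance that is bounded below on some interval. At fixed coupling the bound improves to $L^{1+o(1)}$ for Gaussian potentials, and to a multiple of $L$ for smooth densities with heavier tails. The proofs compare the bottom Lyapunov exponent with the information that a block of the potential carries about one matrix element of the resolvent.
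\end{abstract}

\section{Main results and discussion}
\label{sec-results}

Consider on $\ell^2(\ZZ,\CC^L)$ the operator
$$
(H\psi)(n)=-\psi(n+1)-\psi(n-1)+\Delta_L\psi(n)+\lambda V(n)\psi(n)\;.
$$
Here $-\Delta_L$ is the adjacency matrix of the cycle with $L$ sites (of the path if $L\le2$), $\lambda>0$, and $V(n)=\mbox{diag}(v(n,1),\ldots,v(n,L))$. The $v(n,l)$ are independent and have a common density $\varrho$. Solutions at an energy $E\in\RR$ are propagated by the symplectic matrices
$$
T(n)=\begin{pmatrix}\Delta_L+\lambda V(n)-E&-{\bf 1}\\ {\bf 1}&0\end{pmatrix}.
$$
If $\sigma_L$ denotes the $L$th largest singular value, the bottom Lyapunov exponent, or inverse localization length, is
$$
\gamma_L=\lim_{n\to\infty}\frac1n\,\EE\,\log\sigma_L\big(T(n)\cdots T(1)\big)\;.
$$
It is positive \cite{GM}, and the question is how small it can be. Schulz-Baldes \cite{SB} proved that $\gamma_L\ge\lambda^2/(8L)+\Oo(\lambda^3)$ for centered potentials of unit variance, at non-resonant energies in the spectrum of the free operator. His error term is not controlled in $L$ or $E$, so the estimate says nothing about wide strips at a given coupling. The following bounds have no error term and exclude no energy.

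\begin{theo}
\label{theo-poly}
Let $\varrho$ have finite variance. The bounds below hold for all $L\ge1$, $E\in\RR$ and $0<\lambda\le1$, with $c>0$ depending only on $\varrho$, $p$ and $\alpha$.

\noindent{\rm (i)} If $\varrho$ is absolutely continuous, $\int|\varrho'/\varrho|^p\varrho<\infty$ for some $p\ge2$, and $\alpha>2/p$, then
$$
\gamma_L\;\ge\;c\,\frac{\lambda^3}{L^2}\Big(\frac\lambda L\Big)^{\alpha}.
$$
{\rm (ii)} If $\varrho$ is Lipschitz and strictly positive on a compact interval and vanishes outside it, and $\alpha>0$, then $\gamma_L\ge c\,(\lambda/L)^{3+\alpha}$.

\noindent{\rm (iii)} If $\varrho$ is bounded, and bounded away from zero on some interval, then $\gamma_L\ge c\,(\lambda/L)^{45}$.
\end{theo}

Item (i) covers the Gaussian law with any $\alpha>0$, and item (ii) covers the uniform law. A coupling $\lambda>1$ can be absorbed into $\varrho$. For unbounded potentials we obtain the power of $L$ found in \cite{SB}.

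\begin{theo}
\label{theo-linear}
Let $\varrho\in C^3(\RR)$ have finite variance and satisfy
\begin{equation}
\label{eq-hyp}
|\varrho'(v)|\le C(1+|v|)\varrho(v)\;,\qquad |\varrho^{(j)}(v)|\le C(1+|v|)^{-3}\;,\quad j=0,\ldots,3\;.
\end{equation}
Let $\lambda>0$ and $L\ge3$. The constants below depend only on $\varrho$, $\lambda$ and a bound on $|E|$.

\noindent{\rm (i)} One has $\gamma_L\ge\frac cL\exp\big(-C\sqrt{\log L}\,\log\log L\big)$.

\noindent{\rm (ii)} If also $\varrho(v)\ge c\exp(-C|v|^\kappa)$ for some $0<\kappa<1$, then $\gamma_L\ge c/L$.
\end{theo}

Item (i) applies to the Gaussian law, and item (ii) to the Student laws of finite variance. For the Lloyd model \cite{Llo}, whose mean free path is of order $1/\lambda$, we obtain the predicted order in both parameters.

\begin{theo}
\label{theo-lloyd}
If $\varrho(v)=\frac1\pi(1+v^2)^{-1}$, then $\gamma_L\ge c\,\lambda/L$ for all $L\ge1$, $E\in\RR$ and $0<\lambda\le1$, with an absolute constant $c>0$.
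\end{theo}

To our knowledge, the best previous estimate at fixed coupling is Bourgain's bound $\gamma_L\ge\exp(-L^{1+o(1)})$ for bounded densities \cite{Bou}; see also \cite{BGV}. A polynomial bound is stated as a conjecture in \cite{Dr1}, and Theorem~\ref{theo-poly} proves it for the densities listed. Polynomial bounds were known when $V(n)$ is a full random matrix, starting with Schenker's fluctuation method \cite{Sch}. For such models the optimal order in the width was reached by Drogin \cite{Dr1,Dr2} and, up to $L^{o(1)}$ at arbitrary coupling, by Yin \cite{Yin}. Those arguments use the randomness of the off-diagonal entries of $V(n)$, which is absent here.

The proof has three steps. First, $\gamma_L$ is bounded below by the rate at which successive blocks of the potential reveal a diagonal element of the resolvent (Section~\ref{sec-block}). Second, an absorbing potential screens a block from everything behind it. Absorption is an imaginary shift of the potential, while small real shifts hardly change its law. The two-constants theorem therefore carries a variance bound from the absorbing model to the true one (Section~\ref{sec-abs}). Third, the variance in the absorbing model is bounded below. An integration by parts does this for Theorem~\ref{theo-poly} (Section~\ref{sec-poly}), and a form of Ohm's law does it for Theorems~\ref{theo-linear} and~\ref{theo-lloyd} (Section~\ref{sec-ohm}).

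Several ingredients have a history. Entropy bounds on Lyapunov exponents go back to Furstenberg and Ledrappier \cite{Fur,Led}, and Drogin \cite{Dr2} combined them with integration by parts. Absorbing sites are the voltage probes of B\"uttiker \cite{But}. The Dirichlet energy of the scattering matrix, the one-site comparison in Lemma~\ref{lem-onesite}, and the use of truncated Cauchy laws to remove absorption all appear in the preprint \cite{OAI}, which also combines real shifts with subharmonicity. That work obtains pure point spectrum on $\ZZ^2$ for the uniform law and does not assert exponential decay. A complex martingale interpolation for the Cauchy potential is studied by Sabot \cite{Sab}. No result of \cite{OAI} or \cite{Sab} is assumed below.

Physical arguments \cite{Tho,Ben} suggest that $\gamma_L\ge c\lambda^2/L$ holds uniformly in $L$, $E$ and $\lambda\le1$ when the variance is finite. We do not prove this. In particular, for fixed $L$ and $\lambda\to0$ the estimate of \cite{SB} remains stronger than Theorem~\ref{theo-poly}. Section~\ref{sec-open} locates the losses.

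\section{Reduction to one block}
\label{sec-block}

\subsection{Blocks and boundary data}

Sites are written $x=(n,l)$, and $v_x=v(n,l)$. The sites with a given $n$ form a {\it layer}, and two consecutive layers form a {\it double layer}. Let $B$ consist of the layers $1,\ldots,m$ with $m\ge2$, and let $H_B$ be the restriction of $H$ to $B$.

{\it Boundary data} consist of a vector $u\in\RR^L\setminus\{0\}$ and real symmetric $L\times L$ matrices $M_-$ and $M_+$. The first two are deterministic and are placed on the first layer. The matrix $M_+$ is placed on the last layer and may be random, but is independent of the potential in $B$. For an {\it absorption} $\eta=\mbox{diag}(\eta_x)\ge0$ and $\im\zeta>0$, set
\begin{equation}
\label{eq-Kfw}
K=H_B-E-M_--M_+-i\eta\;,\qquad f=u^tK^{-1}u\;,\qquad w=\frac{f-\zeta}{f-\overline\zeta}\;.
\end{equation}
Then $\im f\ge0$ and $|w|\le1$.

All matrices inverted below are almost surely invertible. Indeed, the determinant is a polynomial in the random $v_x$. Its top coefficient is the determinant of the restriction to the remaining sites, and whenever there are such sites they have $\eta_x>0$.

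Write $\Var X=\EE|X-\EE X|^2$. For $\eta=0$, define
$$
\delta(m)=\inf_{u,M_-,M_+}\ \sup_{\im\zeta>0}\ \Var\,\EE\big[\,w\,\big|\,(v_x)_{x\in B}\big]\;.
$$

\subsection{An entropy bound}

\begin{proposi}
\label{prop-entropy}
If $\EE\log(1+|v_x|)<\infty$, then $\gamma_L\ge\delta(m)/(4m)$ for every $m\ge2$.
\end{proposi}

\pf Let $n=Jm$. Take $t_-,t_+$ standard Cauchy and $u$ uniform on the unit sphere of $\RR^L$, independent of each other and of the potential. With $P_j$ the projection on layer $j$, put
$$
g(t_-,t_+)=u^t\big(H_{[1,n]}-E-t_-P_1-t_+P_n\big)^{-1}u\;.
$$
Let $\Ff_j$ be generated by $u$, $t_-$ and $V(1),\ldots,V(jm)$, and let $\nu_j$ be the law of $g$ given $\Ff_j$. Let $\nu$ be the standard Cauchy law. The chain rule for the relative entropy $D$ gives
\begin{equation}
\label{eq-chain}
\EE\,D(\nu_J\|\nu)\;\ge\;\sum_{j=1}^J\EE\,D(\nu_j\|\nu_{j-1})\;.
\end{equation}

Condition on $\Ff_{j-1}$ and eliminate the layers outside the $j$th block by Schur complements. Up to a known real constant, $g$ then has the form $f$ in (\ref{eq-Kfw}) with $\eta=0$. The new source vector is non-zero, since a solution vanishing on two consecutive layers vanishes everywhere. For $|w|\le1$, Pinsker's inequality gives $D(\nu_j\|\nu_{j-1})\ge\frac12|\int w\,d\nu_j-\int w\,d\nu_{j-1}|^2$. Hence the right side of (\ref{eq-chain}) is at least $J\delta(m)/2$.

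For the left side, note that $t_+\mapsto g$ is rational, real on $\RR$, and maps the upper half-plane to itself. It therefore maps harmonic measure to harmonic measure. Thus $\nu_J$ is the Cauchy law with complex parameter $g_0=g(t_-,i)$, and
$$
D(\nu_J\|\nu)=\log\frac{|g_0+i|^2}{4\im g_0}\;.
$$
By harmonicity, the mean of $\log|g_0+i|$ over $t_-$ is $\log|g(i,i)+i|$. This is at most $\log2$, because $|g(i,i)|^2\le\im g(i,i)$.

Next let $\psi=(H_{[1,n]}-E-t_-P_1-iP_n)^{-1}u$, and define the linear map $A$ on $\CC^L$ by $Au=\psi(n)$. Then $\im g_0=|Au|^2$. With ${\cal T}=T(n)\cdots T(1)$,
$$
\begin{pmatrix}\psi(1)\\ u+t_-\psi(1)\end{pmatrix}={\cal T}^{-1}\begin{pmatrix}i\psi(n)\\ \psi(n)\end{pmatrix}.
$$
By the min-max principle, the $L$-dimensional space of vectors $(i\xi,\xi)$ contains a unit vector whose image under ${\cal T}^{-1}$ has norm at most $\sigma_L({\cal T}^{-1})=\sigma_L({\cal T})$. Therefore $\|A\|^{-1}\le\sqrt{2(1+t_-^2)}\,\sigma_L({\cal T})$. The real part of $A^*A$ has trace at least $\|A\|^2$, so $|Au|^2\ge L^{-1}\|A\|^2(e^tu)^2$ for a real unit vector $e$ independent of $u$. Taking expectations,
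$$
J\delta(m)/2\;\le\;\EE\,D(\nu_J\|\nu)\;\le\;2\,\EE\log\sigma_L({\cal T})+C_L\;,
$$
with $C_L$ independent of $n$. Divide by $n$ and let $J\to\infty$. \qed

\section{Blocks with absorption}
\label{sec-abs}

\subsection{Basic identities}

Define
$$
G=\big(K-\overline\zeta^{\,-1}uu^t\big)^{-1},\qquad
\phi=\frac{\sqrt{\im\zeta}}{f-\overline\zeta}\,K^{-1}u=-\frac{\sqrt{\im\zeta}}{\overline\zeta}\,Gu\;.
$$
The matrix $G$ is symmetric and $\im G^{-1}\le-\eta$. Let $\partial_x$ be the derivative with respect to the diagonal entry $K_{xx}$. The resolvent identity gives
\begin{equation}
\label{eq-deriv}
\partial_xw=-2i\phi_x^2\;,\qquad\partial_y\phi_x=-G_{xy}\phi_y\;,
\end{equation}
\begin{equation}
\label{eq-ward}
1-|w|^2=4\sum_x\eta_x|\phi_x|^2\;,\qquad\sum_y\eta_y|G_{xy}|^2\le\im G_{xx}\;.
\end{equation}
The Schur complement formula at a site $x$ gives
\begin{equation}
\label{eq-rankone}
G_{xx}=\frac1{\lambda v_x-i\eta_x-\xi}\;,\qquad\phi_x=\beta\,G_{xx}\;,\qquad\int\im G_{xx}\,dv_x\le\frac\pi\lambda\;,
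\end{equation}
where $\beta$ and $\xi$ do not depend on $v_x$ or $\eta_x$, and $\im\xi\ge0$. A superscript $0$ will mean that $M_+$ is replaced by $0$.

\begin{lemma}
\label{lem-median}
One can choose $\zeta$ such that $\EE|w^0|^2\le2\Var w^0$.
\end{lemma}

\pf Let $\zeta_1$ be a median of $\re f^0$ and $\zeta_2$ a median of $|f^0-\zeta_1|$. Since $f^0$ is a non-constant rational function of the potential, it has no atoms, so $\zeta_2>0$. Put $\zeta=\zeta_1+i\zeta_2$ and $h=(f^0-\zeta_1)/\zeta_2$. Then
$$
w^0=\frac{|h|^2-1-2i\re h}{|h+i|^2}\;,
$$
so $0$ is a median of both $\re w^0$ and $\im w^0$. A mean and a median differ by at most one standard deviation. Hence $|\EE w^0|^2\le\Var w^0$. \qed

From now on $\zeta$ is chosen in this way, for the absorbing model under consideration.

\subsection{Screening}

For a vector $\chi$ on $B$, let $\Nn_n(\chi)=|\chi(n)|^2+|\chi(n+1)|^2$. Let $R_n(\chi)$ be the sum of $\eta_x|\chi_x|^2$ over the layers after layer $n$.

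\begin{lemma}
\label{lem-screen}
Let $1\le n<m$ and $0<s\le1$.

\noindent{\rm (i)} Suppose that $K\chi$ vanishes on the layers after layer $n$. Then $R_n(\chi)\le\frac12\Nn_n(\chi)$. If also $\eta_x\ge s$ on the layers $n$ and $n+1$, then $R_{n+1}(\chi)\le R_{n-1}(\chi)/(1+2s)$.

\noindent{\rm (ii)} One has $|w-w^0|\le\Nn_n(\phi)+\Nn_n(\phi^0)$.

\noindent{\rm (iii)} If $\eta_x\ge s$ on $k$ disjoint double layers, then $|w-w^0|\le4e^{-sk/2}$.
\end{lemma}

\pf (i) Multiply the equation by $\overline\chi$, sum over the layers after $n$ and take imaginary parts. This gives $R_n=\im\langle\chi(n)|\chi(n+1)\rangle\le\frac12\Nn_n$. Under the extra assumption, $R_{n-1}-R_{n+1}\ge s\Nn_n\ge2sR_n\ge2sR_{n+1}$.

(ii) The resolvent identity gives $w-w^0=2i\,\phi(m)^tM_+\phi^0(m)$. Since both vectors solve the same symmetric recursion, this equals
$$
2i\,\big(\phi(n+1)^t\phi^0(n)-\phi(n)^t\phi^0(n+1)\big)
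$$
for every $1\le n<m$.

(iii) By (\ref{eq-ward}) and (i), the sum of $s\Nn_n(\phi)$ over the last $\lceil k/2\rceil$ of the double layers is at most $\frac14(1+2s)^{-\lfloor k/2\rfloor}\le\frac12e^{-sk/2}$. The same holds for $\phi^0$. Averaging (ii) over these double layers gives $|w-w^0|\le2(sk)^{-1}e^{-sk/2}$. If $sk\le1$, use $|w-w^0|\le2$ instead. \qed

\subsection{Removing the absorption}
\label{sec-remove}

Let $a_x\in\{0,1\}$ be possibly random {\it marks}, with the family $(a_x,v_x)_{x\in B}$ independent of $M_+$. Assume that, given the marks and the unmarked $v_x$, the marked $v_x$ are independent with an absolutely continuous density $\varrho_0$. Put $\ell=\varrho_0'/\varrho_0$. Fix $p\ge2$ and a number $Q\ge1$ such that
\begin{equation}
\label{eq-Q}
\Big(\EE\,\Big|\sum_xa_x\ell(v_x)\Big|^p\Big)^{1/p}\le Q\;.
\end{equation}
For $\im z\le0$, replace $-i\eta$ in (\ref{eq-Kfw}) by $z\,\mbox{diag}(a_x)$, and let $W(z)$ be the average of $w$ over $M_+$. Thus $W(0)$ is the variable in the definition of $\delta(m)$, and $W(-is)$ corresponds to $\eta_x=sa_x$.

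\begin{lemma}
\label{lem-remove}
Let $0<\epsilon\le\frac12$ and $\Var W(-is)\ge d>0$. If
\begin{equation}
\label{eq-shift}
sQ\;\le\;\tfrac12\,\epsilon\,\lambda\,d^{(1+2\epsilon)/p}\;,
\end{equation}
then $\Var W(0)\ge2^{-p}\,d^{1+2\epsilon}$.
\end{lemma}

\pf For each sample, $w$ is a rational function of $z$ bounded by $1$ in the lower half-plane. Hence $z\mapsto W(z)-\EE W(z)$ is holomorphic with values in $L^2$, continuous up to $\RR$, and of norm at most $1$. So $\log\Var W(z)$ is subharmonic and non-positive. Seen from $-is$, the set $\{|t|>s/\epsilon\}$ has harmonic measure at most $\epsilon$. By the two-constants theorem there is a real $t$ with $|t|\le s/\epsilon$ and
$$
\Var W(t)\ge d^{1/(1-\epsilon)}\ge d^{1+2\epsilon}\;.
$$

Now $W(t)$ is $W(0)$ with the marked $v_x$ translated by $t/\lambda$. Let $\Pi$ be their joint density and $\Pi_t$ its translate. Differentiating $\Pi_t^{1/p}$ in $t$ and using (\ref{eq-Q}) gives
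$$
\|\Pi_t^{1/p}-\Pi^{1/p}\|_p\le\frac{|t|\,Q}{p\lambda}\;,
$$
where the norm includes the average over the marks and the unmarked variables. Multiply by $|W(0)-\EE W(0)|^{2/p}\le2$ and apply Minkowski's inequality. This yields
$$
(\Var W(t))^{1/p}\le(\Var W(0))^{1/p}+\frac{sQ}{\epsilon\lambda}\;,
$$
and (\ref{eq-shift}) completes the proof. \qed

\section{Polynomial bounds}
\label{sec-poly}

\subsection{Fluctuations in the absorbing model}

In this section the sites are marked independently, each with conditional probability $\vartheta(v_x)$ for some function $0\le\vartheta\le1$. Thus $\varrho_0$ is proportional to $\vartheta\varrho$. The absorption is $\eta_x=sa_x$. Let $B_1$ consist of the first $m_1\le m$ layers.

\begin{lemma}
\label{lem-ibp}
If $sQ\le\lambda$, then with a constant $C$ depending only on $\|\varrho\|_\infty$,
$$
\Big(\EE\;4\sum_{x\in B_1}\eta_x|\phi_x^0|^2\Big)^2\;\le\;C\,\Big(1+\frac{s\,m_1L}{\lambda}\Big)\,\Var w^0\;.
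$$
\end{lemma}

\pf We drop the superscript $0$. All sums run over the marked sites of $B_1$. For $\theta>0$, put
$$
X_x=\frac{\overline{\phi_x}^{\,2}}{|\phi_x|^2+\theta}\;,\qquad
\partial_x^*=-\partial_x-\frac{\ell(v_x)}\lambda\;,\qquad
\Phi=\sum_x\partial_x^*X_x\;.
$$
By (\ref{eq-deriv}) and (\ref{eq-ward}), the functions $X_x$ and $w$ and all their derivatives in the marked variables are bounded. Integration by parts, conditionally on the marks, gives
\begin{equation}
\label{eq-signal}
\EE\,(w-\EE w)\,\Phi=\EE\sum_xX_x\,\partial_xw=-2i\,\EE\sum_x\frac{|\phi_x|^4}{|\phi_x|^2+\theta}\;.
\end{equation}
Two integrations by parts in the off-diagonal terms give
$$
\EE|\Phi|^2=\EE\sum_x|\partial_x^*X_x|^2+\EE\sum_{x\ne y}\partial_yX_x\;\overline{\partial_xX_y}\;.
$$
One has $|X_x|\le1$ and $|\partial_yX_x|\le4|G_{xy}||\phi_y|(|\phi_x|^2+\theta)^{-1/2}$. The factors involving $\phi$ cancel in the product, so that $|\partial_yX_x||\partial_xX_y|\le16|G_{xy}|^2$. Moreover $\EE\sum_x\ell(v_x)^2\le Q^2$, since $\ell$ has mean zero under $\varrho_0$. By (\ref{eq-ward}) and (\ref{eq-rankone}),
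$$
\EE|\Phi|^2\le\frac{2Q^2}{\lambda^2}+32\,\EE\sum_{x,y}|G_{xy}|^2\le\frac2{s^2}+\frac{32\pi\|\varrho\|_\infty\,m_1L}{\lambda s}\;.
$$
Apply the Cauchy--Schwarz inequality in (\ref{eq-signal}) and let $\theta\to0$. \qed

\subsection{Proof of Theorem \ref{theo-poly}}

Put $\Lambda=2L/\lambda$. Suppose that $s$, $m_1$, $m$ and $d\le c_1/(1+sm_1\Lambda)$ satisfy (\ref{eq-shift}) and, for all boundary data,
\begin{equation}
\label{eq-conditions}
\EE\,4R_{m_1}(\phi^0)\le\tfrac14\;,\qquad\EE|w-w^0|^2\le d\;.
\end{equation}
Here $c_1\le\frac1{16}$ is a small constant. Note that (\ref{eq-shift}) implies $s\le sQ\le\lambda$.

We claim that $\Var w^0\ge4d$. This is clear if $\Var w^0\ge\frac14$. Otherwise Lemma~\ref{lem-median} gives $\EE(1-|w^0|^2)\ge\frac12$. By (\ref{eq-ward}) and (\ref{eq-conditions}), the left side in Lemma~\ref{lem-ibp} is then at least $\frac1{16}$, and the claim follows for small $c_1$. The second condition in (\ref{eq-conditions}) now gives $\Var W(-is)\ge d$. Lemma~\ref{lem-remove} and Proposition~\ref{prop-entropy} yield $\gamma_L\ge c\,d^{1+2\epsilon}/m$.

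In each case we shall have $Q=C\sqrt{qmL}$ with $q=1$ or $q=L$, and (\ref{eq-conditions}) will hold once $sm$ equals a suitable number $\tau\ge1$. Condition (\ref{eq-shift}) is then met by
$$
m=\big\lceil Cq\tau^2L\lambda^{-2}d^{-2(1+2\epsilon)/p}\big\rceil\;,\qquad s=\tau/m\;.
$$
Consequently
\begin{equation}
\label{eq-master}
\gamma_L\;\ge\;c\,\frac{\lambda^2}{q\,\tau^2L}\;d^{(1+2\epsilon)(1+2/p)}\;.
\end{equation}
To find $Q$ we use Rosenthal's inequality \cite{Ros}: for $n$ independent copies of a centered variable $Z$, the $L^p$ norm of their sum is at most $C_p(n^{1/2}\|Z\|_2+n^{1/p}\|Z\|_p)$.

\medskip

(i) The density is bounded because $\varrho'$ is integrable. Take $\vartheta=1$, so that $q=1$. Take $m_1=m$, which makes the first condition in (\ref{eq-conditions}) trivial. By Lemma~\ref{lem-screen}(iii), $\EE|w-w^0|^2\le Ce^{-c\tau}$. Hence (\ref{eq-conditions}) holds with $\tau=C\log\Lambda$ and $d=c/(\tau\Lambda)$. For small $\epsilon$, (\ref{eq-master}) is the claim.

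\medskip

(ii) Fix a large $p$. Let $\vartheta(v)=\min\{1,CL\,{\rm dist}(v)\}^p$, where ${\rm dist}(v)$ is the distance to the endpoints of the support. For large $C$, a site is unmarked with probability at most $1/(4L)$. A double layer is then fully marked with probability at least $\frac12$. So, except with probability $Ce^{-cm}$, there are at least $m/8$ disjoint fully marked double layers. As $s\le1$, Lemma~\ref{lem-screen}(iii) again gives $\EE|w-w^0|^2\le Ce^{-c\tau}$. Furthermore $\int|\ell|^r\varrho_0\le CL^{r-1}$ for $r=2$ and $r=p$, so Rosenthal's inequality allows $q=L$. The choices made in (i) now give the claim.

\medskip

(iii) Take $p=20$ and $\epsilon=\frac1{20}$. Choose $\vartheta$ such that $\varrho_0$ is an affine image of a multiple of $(1-v^2)_+^p$. Then $q=1$. Fully marked double layers are now too rare to be of use, and we use a decoupling estimate as in \cite{AM} instead.

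Since $\varrho$ is bounded and has finite variance, $\int\varrho(v)|v-\omega|^{-1/2}dv\le C(1+|\omega|)^{-1/2}$ for all $\omega\in\CC$. On the support of $\varrho_0$ one has $|v-is/\lambda-\omega|\le C(1+|\omega|)$. Apply both facts to (\ref{eq-rankone}) with $\omega=\xi/\lambda$. Together with Jensen's inequality they give
$$
\EE|\phi_x|^{1/2}\le C\,\big(\EE\,a_x|\phi_x|^2\big)^{1/4}\;.
$$
Sum over the first $m'\ge2$ layers, and use H\"older's inequality and (\ref{eq-ward}). The sum is at most $C(m'L)^{3/4}s^{-1/4}$, and the same holds for $\phi^0$. Hence some double layer $(n,n+1)$ among the first $m'$ layers satisfies
$$
\EE\big[\Nn_n(\phi)^{1/4}+\Nn_n(\phi^0)^{1/4}\big]\le CL^{3/4}(sm')^{-1/4}\;.
$$
Recall that $4R_{m_1}\le1$ and $|w-w^0|\le2$. Lemma~\ref{lem-screen}(i) with $m'=m_1$, and Lemma~\ref{lem-screen}(ii) with $m'=m$, give
$$
\EE\,4R_{m_1}(\phi^0)\le CL^{3/4}(sm_1)^{-1/4}\;,\qquad\EE|w-w^0|^2\le CL^{3/4}\tau^{-1/4}\;.
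$$
Thus (\ref{eq-conditions}) holds with $m_1=\lceil CL^3/s\rceil$, $d=c\Lambda^{-4}$ and $\tau=C\Lambda^{19}$. Since $4(1+2\epsilon)(1+2/p)<5$, (\ref{eq-master}) gives $\gamma_L\ge c\Lambda^{-45}$. \qed

\section{Bounds from Ohm's law}
\label{sec-ohm}

\subsection{The Dirichlet energy}

The block now consists of the first layer, a {\it wire} of $N\ge2$ layers, and a {\it screen} of $k\ge2$ layers. There is no absorption on the first layer, and $\eta_x=s>0$ on the screen. We aim to show that
\begin{equation}
\label{eq-ohm}
\EE\,(1-|w^0|^2)\le\tfrac12\qquad\mbox{if $\eta_x=0$ on the wire},
\end{equation}
uniformly in $u$, $M_-$, $\zeta$, $s$ and $k$. Given (\ref{eq-ohm}), Lemma~\ref{lem-median} yields $\Var w^0\ge\frac14$. If $sk$ is a large constant and $s\le1$, Lemma~\ref{lem-screen}(iii) then yields
\begin{equation}
\label{eq-varW}
\Var\big(\mbox{average of $w$ over $M_+$}\big)\ge\tfrac1{16}\;.
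\end{equation}

In proving (\ref{eq-ohm}) we take $M_+=0$ and allow absorption on the wire. Let $Y$ be the real matrix with the columns $(\im\overline\zeta^{\,-1})^{1/2}u$ and $\sqrt{\eta_x}\,\delta_x$, for $x$ in the wire or the screen. The columns are called {\it ports}. Since $\im G^{-1}=-YY^t$, the scattering matrix
$$
S={\bf 1}+2i\,Y^tGY
$$
is symmetric and unitary. Give position $0$ to the port $u$, position $j$ to the ports of the $j$th wire layer, and position $N+1$ to those of the screen. Let $\mu$ be the diagonal matrix of the positions divided by $N+1$, and define
$$
F=\frac12\sum_{i,j}|S_{ij}|^2(\mu_i-\mu_j)^2=\Tr\mu^2-\Tr(\mu S\mu S^*)\;.
$$
If the wire does not absorb, then $F=1-|w^0|^2$ by (\ref{eq-ward}).

\begin{lemma}
\label{lem-initial}
If $\eta_x=\eta\in(0,1]$ on the whole wire, then $F\le6L/(\eta N)$ for every potential.
\end{lemma}

\pf For $0\le a<b\le N+1$, let $S^{a,b}$ be the part of $S$ that maps the positions $\le a$ to the positions $\ge b$. Two positions $i<j$ enclose at least $(j-i)^2/2$ such pairs $(a,b)$. Hence
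$$
F\le\frac2{(N+1)^2}\sum_{a<b}\|S^{a,b}\|_{\rm HS}^2\;.
$$
A source at positions $\le a$ produces a vector that solves the homogeneous equation beyond position $a$. There it is determined by its value on the last layer, so $S^{a,b}$ has rank at most $L$. Unitarity and Lemma~\ref{lem-screen}(i) give $\|S^{a,b}\|^2\le(1+2\eta)^{-\lfloor(b-a-1)/2\rfloor}$. Summing the geometric series gives the claim. \qed

For a wire site $x$, define
$$
\Dd_x=|(\mu-\mu_x)Y^tG\delta_x|^2\;,\qquad\mbox{so that}\qquad\sum_{x\in{\rm wire}}2\eta_x\Dd_x\le F\;.
$$
The next lemma is a version of the single-port comparison of \cite{OAI}.

\begin{lemma}
\label{lem-onesite}
Fix a wire site $x$, put $\nu=\lambda v_x-i\eta_x$, and let $\xi$ be as in {\rm (\ref{eq-rankone})}. Then
$$
F=F_\infty+\re\frac b{\nu-\xi}-\frac{4b_1}{|\nu-\xi|^2}\;,\qquad\Dd_x=\frac{D}{|\nu-\xi|^2}\;,
$$
where $F_\infty,b,b_1,D$ do not depend on $\nu$, $|b|\le4D$, and $0\le b_1\le D\im\xi$. In particular, the average of $F$ over a Cauchy shift of $\nu$ of width $\eta$ is at most its value at $\nu-i\eta$.
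\end{lemma}

\pf Subtract $\mu_x$ from $\mu$. This leaves $F$ unchanged and removes the port $x$ from the trace formula. On the other ports, the Schur complement formula gives
$$
Y^tG\delta_x=\frac{\theta}{\nu-\xi}\;,\qquad S=S_\infty+\frac{2i}{\nu-\xi}\,\theta\theta^t\;,
$$
with $S_\infty$ unitary and $\theta$ independent of $\nu$. The identity $\im G_{xx}=|Y^tG\delta_x|^2$ shows that $|\theta|^2=\im\xi$. Expanding the trace gives the formulas, with
$$
D=|\mu\theta|^2\;,\qquad b=-4i\,\theta^t\mu S_\infty^*\mu\theta\;,\qquad b_1=(\theta^*\mu\theta)^2\;.
$$
The bounds follow from the Cauchy--Schwarz inequality. If $\im\xi=0$, then $F$ is constant. Otherwise $F$ is bounded and superharmonic in $\im\nu\le0$, which gives the last statement. \qed

\subsection{Proof of Theorem \ref{theo-lloyd}}

The function $w$ is bounded and holomorphic in each $\lambda v_x$ in the lower half-plane. Averaging it over the Cauchy variables of the screen therefore replaces each of them by $-i\lambda$. So we consider the screen with zero real potential and $s=\lambda$.

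Apply Lemma~\ref{lem-onesite} at one wire site after another, and then Lemma~\ref{lem-initial}. This gives $\EE(1-|w^0|^2)\le6L/(\lambda N)$. Hence (\ref{eq-varW}) holds for $N=\lceil12L/\lambda\rceil$ and $k=\lceil C/\lambda\rceil$. Taking a conditional expectation does not increase the variance, so $\delta(N+k+1)\ge\frac1{16}$. Proposition~\ref{prop-entropy} concludes the proof. \qed

\subsection{Deforming the density}

Assume now the hypotheses of Theorem~\ref{theo-linear}, and absorb $\lambda$ into $\varrho$, so that $\lambda=1$. We would like to write $\varrho$ as the convolution of a density $\varrho_\eta$ with a Cauchy law of width $\eta$. The tails of $\varrho$ are too light for this, so we settle for an approximation.

For $\im\omega>0$, write $\hat g(\omega)=\int g(v)(v-\omega)^{-1}dv$. If $\int g=0$, then $\omega^2\hat g=\widehat{v^2g}-\int vg$. The transform of a Lipschitz function in $L^2$ is bounded and continuous up to $\RR$. Applying this to $g=\varrho'$ and $g=\varrho''$, we obtain from (\ref{eq-hyp})
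\begin{equation}
\label{eq-stieltjes}
|\hat\varrho\,'(\omega)|+|\hat\varrho\,''(\omega)|\le C(1+|\omega|)^{-2}\;.
\end{equation}

The first inequality in (\ref{eq-hyp}) implies $\varrho(v)\ge ce^{-Cv^2}$. Put $\kappa=2$ in case (i) of the theorem, and in both cases let $r=r(\eta)=c\,(\log\frac1\eta)^{1/\kappa}$. For small $c$ and $\eta\le\eta_0$, one has $2\le r\le\eta^{-1/2}$, and $\varrho\ge\eta^{1/2}$ on $[-r,r]$.

Fix a smooth even real function $h$ supported in $[-1,1]$ with $h(0)=1/\pi$. Then $\hat h(i0)=i$, and $|\hat h|+|\hat h'|\le C(1+|\omega|)^{-1}$. The function $-\hat\varrho\,'(\omega)\,\hat h(\omega/r)$ is holomorphic in the upper half-plane, continuous up to $\RR$, and $\Oo(|\omega|^{-2})$. It is therefore the transform $\hat q_\eta$ of the real function
$$
q_\eta(v)=-\varrho'(v)\,\re\hat h(v/r)-h(v/r)\,\re\hat\varrho\,'(v)\;,
$$
and $\int q_\eta=0$. By (\ref{eq-hyp}), $|q_\eta|\le Cr\varrho+C{\bf 1}_{[-r,r]}\le C\eta^{-1/2}\varrho$. Define
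$$
\varrho_\eta=\varrho+\int_0^\eta q_{\eta'}\,d\eta'\;,\qquad\mbox{so that}\qquad|\varrho_\eta-\varrho|\le C\eta^{1/2}\varrho\;.
$$
After decreasing $\eta_0$, this is a probability density between $\varrho/2$ and $2\varrho$. By (\ref{eq-stieltjes}), $|\hat\varrho_\eta\,'-\hat\varrho\,'|\le C\eta(1+|\omega|)^{-2}$. Since $\eta\le1/r$, it follows that
\begin{equation}
\label{eq-residual}
|\hat q_\eta(\omega)+i\hat\varrho_\eta\,'(\omega)|\;\le\;C\,\frac{\min\{1,|\omega|/r\}+1/r}{1+|\omega|^2}\;.
\end{equation}

Let $\EE_\eta$ denote the expectation when the wire sites have density $\varrho_\eta$ and absorption $\eta$, while the other sites keep the density $\varrho$. The error in (\ref{eq-residual}) will matter only at sites where $G_{xx}$ is small. The next lemma shows that these sites carry little of the energy.

For a wire site $x$, let $\Psi(y)=(\mu-\mu_x)Y^tG\delta_y$. Let $\Dd_x^*$ be the sum of $|\Psi(y)|^2$ over $y=x$ and the neighbors $y$ of $x$ in the wire.

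\begin{lemma}
\label{lem-small}
For all $\theta>0$,
$$
\EE_\eta\big[\,\Dd_x\,{\bf 1}(|v_x|\le1,\ |G_{xx}|\le\theta)\big]\;\le\;C\min\{1,\theta\}\;\EE_\eta\,\Dd_x^*\;.
$$
\end{lemma}

\pf Since $\Dd_x\le\Dd_x^*$, we may assume that $\theta$ is small. On the event in question, the equation $(G^{-1}G)_{xx}=1$ forces $|G_{xy}|\ge\frac18$ for some neighbor $y$ of $x$. It suffices to treat each neighbor separately.

Fix $y$ and all variables except $v_y=t$. Then $t\mapsto G_{xx}$ is a M\"obius map with derivative $-G_{xy}^2$. The part of a circle or line inside a disc of radius $\theta$ has length at most $2\pi\theta$. Therefore
\begin{equation}
\label{eq-length}
\int|G_{xy}|^2\,{\bf 1}(|G_{xx}|\le\theta)\,dt\le2\pi\theta\;.
\end{equation}
For another value $t'\in[-1,1]$ of $v_y$, the resolvent identity reads
$$
\Psi_t(x)=\Psi_{t'}(x)-(t-t')\,G_{xy}(t)\,\Psi_{t'}(y)\;.
$$
Where $|G_{xy}(t)|\ge\frac18$, this gives
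$$
\Dd_x(t)\le C(1+t^2)\,|G_{xy}(t)|^2\big(|\Psi_{t'}(x)|^2+|\Psi_{t'}(y)|^2\big)\;.
$$
The last factor is at most $\Dd_x^*(t')$ if $y$ is in the wire. At most one neighbor lies outside the wire. For that one, the equation $\sum_z(G^{-1})_{zx}\Psi(z)=(\mu-\mu_x)Y^t\delta_x=0$ and $|v_x|\le1$ bound the last factor by $C\Dd_x^*(t')$.

The density of $v_y$ is at most $C/(1+t^2)$, and is bounded below on $[-1,1]$. Integrate over $t$ using (\ref{eq-length}), and then average over $t'$. \qed

\subsection{Proof of Theorem \ref{theo-linear}}

Put $\Ee(\eta)=\EE_\eta F$. Its derivative is a sum over the wire sites $x$, each term accounting for the change of the density and the absorption at $x$. Fix $x$ and the other variables, and put $\omega=\xi+i\eta$. By Lemma~\ref{lem-onesite},
$$
\int F\,\varrho_\eta(v_x)\,dv_x=F_\infty+\re\big[\,b_2\,\hat\varrho_\eta(\omega)\big]\;,\qquad
b_2=b+\frac{4ib_1}{\im\xi+\eta}\;,\qquad|b_2|\le8D\;.
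$$
Differentiating $b_2$ in $\eta$ contributes $4b_1(\im\xi+\eta)^{-2}\im\hat\varrho_\eta(\omega)\ge0$. The term of the site $x$ is therefore at least $-8D\,|\hat q_\eta(\omega)+i\hat\varrho_\eta\,'(\omega)|$.

For $|v_x|\le1$, one has $D/(1+|\omega|^2)\le2\Dd_x$ and $|\omega|\le1+1/|G_{xx}|$. As this event has probability bounded below, (\ref{eq-residual}) gives
$$
\Ee'(\eta)\ge-C\sum_x\EE_\eta\Big[{\bf 1}(|v_x|\le1)\,\Dd_x\Big(\min\Big\{1,\frac1{r|G_{xx}|}\Big\}+\frac1r\Big)\Big]\;.
$$
Write the minimum as $\int_0^1{\bf 1}(|G_{xx}|\le1/(rt))\,dt$ and apply Lemma~\ref{lem-small}. This yields
$$
\Ee'(\eta)\ge-C\,\frac{\log r}r\,\sum_x\EE_\eta\Dd_x^*\;.
$$
For $y$ adjacent to $x$, one has $|\Psi(y)|^2\le2\Dd_y+2N^{-2}\im G_{yy}$. By (\ref{eq-rankone}) and $\sum_y2\eta\Dd_y\le F$, the last sum is at most $C(\Ee(\eta)/\eta+L/N)$. Gronwall's inequality, started from Lemma~\ref{lem-initial} at $\eta_0$, now gives for $\eta_1\le\eta_0$
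\begin{equation}
\label{eq-gronwall}
\Ee(\eta_1)\;\le\;C\,\frac LN\,\exp\Big(C\int_{\eta_1}^{\eta_0}\frac{\log r(\eta)}{r(\eta)}\,\frac{d\eta}\eta\Big)\;.
\end{equation}

It remains to remove the absorption $\eta_1$. Let $\tilde\varrho$ be the convolution of $\varrho_{\eta_1}$ with the Cauchy law of width $\eta_1$. By Lemma~\ref{lem-onesite}, a non-absorbing wire with density $\tilde\varrho$ has mean energy at most $\Ee(\eta_1)$. Since $\varrho'$ is integrable, $\|\tilde\varrho-\varrho\|_1\le C\eta_1^{1/2}$. For a non-absorbing wire $0\le F=1-|w^0|^2\le1$. Hence, for the true density,
$$
\EE\,(1-|w^0|^2)\le\Ee(\eta_1)+CNL\,\eta_1^{1/2}\;.
$$
Take $\eta_1=c\,(NL)^{-2}$, so that the last term is at most $\frac14$. In case (ii) the integral in (\ref{eq-gronwall}) is bounded, because $1/\kappa>1$. Thus (\ref{eq-ohm}) holds with $N=\lceil CL\rceil$. In case (i) the integral is at most $C\sqrt{\log(NL)}\,\log\log(NL)$, and (\ref{eq-ohm}) holds with
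$$
N=\big\lceil CL\exp\big(C\sqrt{\log L}\,\log\log L\big)\big\rceil\;.
$$

Finally, mark exactly the sites of the screen. By (\ref{eq-hyp}) and the finite variance, $\int|\varrho'/\varrho|^2\varrho<\infty$. So (\ref{eq-Q}) holds with $p=2$ and $Q=C\sqrt{kL}$. Let $sk$ be the constant required for (\ref{eq-varW}), and take $k=\lceil CL\rceil$. Then (\ref{eq-shift}) holds with $d=\frac1{16}$ and $\epsilon=\frac12$. Lemma~\ref{lem-remove} gives $\delta(N+k+1)\ge c$, and Proposition~\ref{prop-entropy} completes the proof. \qed

\section{Comments on the remaining gap}
\label{sec-open}

The remarks in this section are heuristic and are not used above. The bound in Theorem~\ref{theo-poly}(i) differs from the expected $\lambda^2/L$ by essentially one factor $\lambda/L$. This factor is the variance obtained from Lemma~\ref{lem-ibp}, on a block whose length $L/\lambda^2$ is already that of the expected localization length.

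The factor $\lambda$ comes from the spectral averaging bound in (\ref{eq-rankone}), and should disappear at energies where the density of states is of order one. The factor $1/L$ arises because the proof allows the wave to be ballistic throughout the block. Section~\ref{sec-ohm} excludes ballistic motion, but it needs potential values that are large compared with the hopping. This is why Theorem~\ref{theo-linear} requires unbounded support and has poor constants at small $\lambda$. A proof of (\ref{eq-ohm}) with $N$ of order $L/\lambda^2$ would give the expected bound for every density in Theorem~\ref{theo-poly}(i). Singular distributions, such as Bernoulli potentials, are outside the scope of the method.

\end{document}
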